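\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Rs}{\mathbb R^N_*}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\Pp}{\mathcal P}
\newcommand{\eps}{\epsilon}

\title[Singularity profiles of the Yamabe flow]{Singularity profiles of the complete Yamabe flow along a submanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the singularities, prior to extinction, of the Yamabe flow starting from a complete metric $a\,\mathrm{dist}(\cdot,\Sigma)^{-2}h$, where $\Sigma$ is a submanifold of dimension $3\le k<(N-2)/2$ in an arbitrary closed manifold $(M^N,h)$. No symmetry, conformal flatness or genericity is assumed. The end closes up continuously, the point $z\in\Sigma$ being filled in at time $a(z)$, so that the {\em singular times fill intervals}. Exactly two profiles occur. At a regular point of $a|_\Sigma$ the profile is an explicit {\em steady soliton}. At a critical point it is a complete {\em shrinker} with an anomalous exponent, followed by an {\em expander}. In particular, a first singularity which precedes extinction is of Type I. Neither the steady soliton nor the shrinker is a gradient soliton.
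\end{abstract}

\maketitle

\section{Introduction}

Let $(M,h)$ be a closed connected Riemannian manifold of dimension $N$ and let $\Sigma\subset M$ be a closed submanifold of dimension $k<(N-2)/2$. We fix a smooth positive function $\rho$ on $M\setminus\Sigma$ which equals $\mathrm{dist}_h(\cdot,\Sigma)$ near $\Sigma$. We study the {\em Yamabe flow}
\begin{equation}\label{yf}
\frac{\partial g}{\partial t}=-\frac{R}{(N-1)j}\,g,\qquad g(0)=a\,\rho^{-2}h,\qquad j:=N-2k-2,
\end{equation}
on $M\setminus\Sigma$, where $a\in C^\infty(M)$ is positive. The constant $(N-1)j$ only fixes the unit of time. The initial metric is complete with bounded geometry, and at infinity it is modeled on multiples of $\mathbb H^{k+1}\times S^{N-k-1}$. Our aim is to describe {\em every singularity} which the flow meets before it becomes extinct, including those that come after the first singular time.

On closed manifolds the flow, which goes back to Hamilton \cite{H}, is well understood through the work of Chow \cite{Ch}, Ye \cite{Y}, Schwetlick and Struwe \cite{SS} and Brendle \cite{B1,B2}. On non-compact manifolds singularities can form at spatial infinity. Daskalopoulos, King and Sesum \cite{DKS} found their profiles for conformally flat metrics on $\R^N$ with a cylindrical end, when the initial data are close to a shrinking soliton in a (weighted) $L^1$ sense. They also showed that the flow may survive the loss of its end. Type II singularities in the same setting were found by Choi and Daskalopoulos \cite{CD} and by Choi, Daskalopoulos and King \cite{CDK}. In our notation these works concern a point $\Sigma$ in the round sphere, and their models are rotationally symmetric {\em gradient solitons}, that is, solutions of
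\begin{equation}\label{grad}
\nabla^2f=(R-c)\,g,\qquad c\in\R;
\end{equation}
see \cite{DS,CSZ}. The problem of showing that gradient solitons model the singularities of complete flows in general was raised in \cite{DKS}.

Ends along a submanifold with $k<(N-2)/2$ are the natural ones for positive scalar curvature, by the results of Schoen and Yau \cite{SY} and Mazzeo and Pacard \cite{MP}. Schulz \cite{Sc} proved that in this range $\Sigma$ stays removable under the flow if it is removable initially. To our knowledge, the singularities of flows that start from {\em complete} metrics with such ends have not been described before. We will see that they are modeled on solitons, but not on gradient ones.

\medskip
Throughout we assume $k\ge2$, so that $N\ge7$, and we set
$$d=N-k,\qquad m=\frac{N-2}{N+2},\qquad \kappa=\frac{N-2}2,\qquad \nu=\frac{N-6}4 .$$
Note that $\kappa=k+j/2$ and $d-2=\kappa+j/2$. We write
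$$\hat g=\rho^{-2}h,\qquad g=W\hat g=w\,h,\qquad v=w^{\kappa/2},\qquad u=v^{1/m}=vw .$$
Then \eqref{yf} becomes the fast diffusion equation
\begin{equation}\label{fd}
jm\,u_t=jw\,v_t=Lv,\qquad L=\Delta_h-\tfrac{N-2}{4(N-1)}R_h .
\end{equation}
Our first result locates the singularities.

\begin{thm}\label{thm-tail}
Let $k\ge2$. Problem \eqref{yf} has a unique maximal smooth solution on $(M\setminus\Sigma)\times[0,T^*)$. We have $T^*\ge\max_\Sigma a$, and if $T^*<\infty$ then $u(\cdot,t)\to0$ in $L^1(M,h)$ as $t\to T^*$. On every bounded time interval
\begin{equation}\label{lip}
|W-(a-t)_+|\le C\rho .
\end{equation}
The metric $g(t)$ is complete with bounded curvature for $t<T_1:=\min_\Sigma a$. It extends smoothly across $\{z\in\Sigma:a(z)<t\}$.
\end{thm}

Thus the end is closed at $z_0\in\Sigma$ at the time $T=a(z_0)$. To see how this happens we use Fermi coordinates $x=(y,z)\in\R^d\times\R^k$ centered at $z_0$, so that $\rho=|y|$. We put $r=|x|$ and $\Rs=\{x\in\R^N:y\ne0\}$. Blow-up limits solve the {\em flat equation}, by which we mean \eqref{fd} on $\Rs$ with $h=dx^2$.

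\begin{thm}\label{thm-reg}
Let $k\ge2$, let $z_0\in\Sigma$ be a point where $\xi:=\nabla(a|_\Sigma)(z_0)\neq0$, and let $T=a(z_0)$. As $\lambda\to0$, the functions $\lambda^{-1}W(\lambda x,T+\lambda t)$ converge smoothly on compact subsets of $\Rs\times\R$ to the steady soliton
\begin{equation}\label{steady}
S_\xi=\tfrac12\Big(\xi\cdot z-t+\sqrt{(\xi\cdot z-t)^2+|\xi|^2\rho^2}\,\Big).
\end{equation}
\end{thm}

The first singularity forms at the minimum points of $a|_\Sigma$, where Theorem \ref{thm-reg} does not apply. Its profile is a self-similar solution of the second kind: the exponent is fixed by a nonlinear eigenvalue problem.

\begin{thm}\label{thm-ss}
Let $k\ge3$. There is exactly one $q\in(0,2)$ for which the flat equation has a solution
$$W=U(\rho,t)=|t|\,\phi\big(\rho\,|t|^{-1/q}\big),\qquad t<0,$$
that is strictly increasing in $\rho$ and decreasing in $t$, with $\phi(\eta)=1+O(\eta^2)$ as $\eta\to0$. It satisfies
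\begin{equation}\label{qrange}
\max\Big\{2m,\frac{4k}{N-2}\Big\}<q<2 .
\end{equation}
The solution is unique up to dilations of $\rho$, and can be normalized so that $U(\rho,t)\to\rho^q$ as $t\to0$.
\end{thm}

We will show that $U$ has exactly one smooth positive continuation to $t\ge0$ with $U\le C(1+r)^q$. This continuation, still called $U$, is an expander which is smooth across $\rho=0$.

\begin{thm}\label{thm-crit}
Let $k\ge3$. The following hold.
\begin{itemize}
\item Let $z_0$ be any critical point of $a|_\Sigma$ with $T:=a(z_0)<T^*$. There is $b>0$ such that, as $\lambda\to0$,
$$\lambda^{-q}\,W(\lambda x,T+\lambda^qt)\to U(b\rho,t)$$
smoothly on compact subsets of $\Rs\times\R$.
\item Suppose $T_1<T^*$, which is automatic if $a|_\Sigma$ is not constant. Then the first singularity is of Type I, that is, $|\mathrm{Rm}|\le C/(T_1-t)$ for $t<T_1$.
\end{itemize}
\end{thm}

\begin{rem}
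Both limits have positive scalar curvature at $t=0$. Hence for $k\ge3$ the curvature of $g(t)$ is unbounded at {\em every} time $t\in a(\Sigma)$ below $T^*$. We show in section \ref{sec-geom} that neither $S_\xi$ nor the shrinker $U$ satisfies \eqref{grad} for any $f$ and $c$. Since $h$ and $a$ are arbitrary, these non-gradient profiles cannot be removed by perturbing the data within our class. One can of course let the base points run into the end faster, but then one sees only the shrinking product $\mathbb H^{k+1}\times S^{d-1}$ and not the closing of the end.
\end{rem}

\begin{rem}
In \cite{DKS} the similarity exponent $\beta$ is read off from the tail of the initial data. Here $\beta=1/q$ depends only on $N$ and $k$. By \eqref{qrange} it lies below the value $1/(2m)$ above which the $L^1$ contraction argument of \cite{DKS} works.
\end{rem}

Several ingredients come from earlier work. The traveling wave behind \eqref{steady} was used by Fila, King, Takahashi and Yanagida \cite{FKTY} in the complementary range of exponents, where its singular set grows. Anomalous exponents for fast diffusion go back to King \cite{K}. Expanders and the delayed disappearance of point singularities are discussed by V\'azquez \cite{V}. In the variable $\log\rho$ our shrinker is a pushed front, and the barriers of section \ref{sec-crit} adapt the drifting fronts of Fife and McLeod \cite{FM} and Rothe \cite{R}. The use of potentials to prove uniqueness follows Pierre \cite{P} and Herrero and Pierre \cite{HP}.

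\medskip
{\noindent\em Further Discussion.} We do not treat $k\le1$, critical points when $k=2$, or the profile at the extinction time when $T^*=\max_\Sigma a$. The restrictions on $k$ enter because $\rho^s$ is strictly superharmonic on $\mathbb H^{k+1}$ only for $0<s<k$, and we need $s=1$ at regular points and $s=2$ at critical points. If $T^*>\max_\Sigma a$, the solution eventually becomes a smooth Yamabe flow on the closed manifold $M$.

\medskip
The paper is organized as follows. In section \ref{sec-ss} we construct the solitons and prove Theorem \ref{thm-ss}. Section \ref{sec-uniq} contains two uniqueness theorems for the flat equation. Theorems \ref{thm-tail}, \ref{thm-reg} and \ref{thm-crit} are proved in sections \ref{sec-tail}, \ref{sec-reg} and \ref{sec-crit}.

\section{Self-similar solutions}\label{sec-ss}

Gradients and inner products are taken with respect to $\hat g$ unless indicated otherwise. We write $D=\rho\,\partial_\rho$, and $A\asymp B$ means that $A/B$ lies between two positive constants. In terms of $W$ the flow reads
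\begin{equation}\label{eqW}
\Pp[W]:=j(W_t+1)-\N(W)+E=0,\qquad \N(W):=\frac{\hat\Delta W}W+\nu\frac{|\nabla W|^2}{W^2},
\end{equation}
where $E=R_{\hat g}/(N-1)-j$. The expression $\Pp[W]$ is a positive multiple of $jm\,u_t-Lv$. In the flat case $E=0$, the equation is invariant under $W\mapsto\vartheta^{-1}W(\lambda x,\vartheta t)$ for all $\lambda,\vartheta>0$, and on functions of $\rho$ the operator $\N$ reduces to
$$\N_0(W)=\frac{D^2W-kDW}{W}+\nu\Big(\frac{DW}W\Big)^2 .$$

\subsection{The steady soliton}
After a rotation and a dilation, $\xi=e_1$. Let $\varrho=((z_1-t)^2+\rho^2)^{1/2}$. For $W=S_\xi$ the function $\psi=1/w$ equals $2(\varrho-z_1+t)$. Its Euclidean derivatives satisfy $\psi_t=\psi/\varrho$, $\Delta\psi=2d/\varrho$ and $|\partial_x\psi|^2=4\psi/\varrho$. Since $j=2d-N-2$, we get
$$j\psi_t=\psi\Delta\psi-\tfrac{N+2}4|\partial_x\psi|^2,$$
which is the flat equation.

\subsection{The shrinker}

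\begin{proof}[Proof of Theorem \ref{thm-ss}]
Let $\beta\ge1/2$, $\sigma=\log(\rho|t|^{-\beta})$, $W=|t|\Phi(\sigma)$ and $X=\Phi'/\Phi$. The flat equation becomes
\begin{equation}\label{sys}
\Phi'=\Phi X,\qquad X'=Q(X)-jV,
\end{equation}
where
$$V=\Phi(1-\beta X)=-W_t,\qquad Q(X)=j+kX-\tfrac\kappa2X^2=\tfrac12(2-X)(j+\kappa X).$$
It follows that
\begin{equation}\label{eqV}
V'=XV+\beta\Phi\,(jV-Q(X)).
\end{equation}
The eigenvalues at $(\Phi,X)=(1,0)$ solve $\gamma^2-(k+j\beta)\gamma+j=0$. This polynomial is negative at $\gamma=2$ because $k\ge3$. So the eigenvalues satisfy $0<\gamma_-<2<\gamma_+$. The {\em fast orbit} is the branch of the strong unstable manifold with $X\sim\gamma_+(\Phi-1)>0$. It depends continuously on $\beta$.

Let $\mathcal A$ be the set of $\beta$ for which the fast orbit first leaves the strip $0<X<1/\beta$ through $X=1/\beta$, and let $\mathcal B$ be the set for which it first leaves through $X=0$. We have $X'<0$ on $\{X=0,\Phi>1\}$, and $X'>0$ on $\{X=1/\beta\}$ if $\beta>1/2$. For $\beta=1/2$ the line $X=2$ is invariant. Hence $\mathcal A$ and $\mathcal B$ are disjoint and relatively open in $[1/2,\infty)$. The solutions described in the theorem are exactly the fast orbits with $\beta=1/q\notin\mathcal A\cup\mathcal B$.

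Suppose the fast orbit stays in the strip. Then $\Phi\to\infty$, since otherwise $X\to0$ while $X'$ has a negative limit. If $jV(\sigma_0)>\sup_{\sigma\ge\sigma_0}Q(X)$ for some $\sigma_0$, then $V$ increases afterwards by \eqref{eqV}. This gives $X'\le-c<0$, which is impossible. So $V$ is bounded, $X=1/\beta-O(1/\Phi)$, and $\limsup jV\le Q(1/\beta)$. If $jV\le Q(1/\beta)-c$ at a large value of $\sigma$, then $V'\le-1$ afterwards, which is also impossible. Therefore
\begin{equation}\label{lim}
X\to1/\beta,\qquad jV\to Q(1/\beta),\qquad e^{-\sigma/\beta}\Phi\to\mathrm{const}>0 .
\end{equation}

For $\beta=1/2$ we have $X'=\frac12(2-X)(j+\kappa X-j\Phi)$. This is negative in the strip for large $\Phi$, so \eqref{lim} fails and $1/2\in\mathcal B$. For $\beta=1/(2m)$, substitution shows that the half-line $X=(j/\kappa)(\Phi-1)>0$ is an orbit. As $j/\kappa<2$, the fast orbit lies above it, and so $1/(2m)\in\mathcal A$. Hence some $\beta\in(1/2,1/(2m))$ belongs to neither set.

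This $\beta$ is unique. Indeed, while $X>0$ the fast orbit is a graph with
$$\frac{dX}{d\Phi}=j\beta+\frac{Q(X)-j\Phi}{\Phi X},$$
and its initial slope $\gamma_+$ increases with $\beta$. So the graph increases with $\beta$, whereas the limit $1/\beta$ in \eqref{lim} decreases. We set $q=1/\beta$. The normalization is possible by \eqref{lim}.

It remains to show $q>2k/\kappa$. Otherwise $Q(X)-j\ge\frac\kappa2X(q-X)=\frac\kappa2XV/(\beta\Phi)$, and \eqref{eqV} gives $V'\le\beta j\Phi(V-1)$. As $\sigma\to-\infty$ we have
\begin{equation}\label{V1}
1-V\sim(\beta\gamma_+-1)(\Phi-1)>0 .
\end{equation}
So $1-V$ would grow exponentially, contradicting $V>0$.
\end{proof}

Note that $q>2m>1$. From now on $\gamma:=\gamma_+>2$.

\begin{lem}\label{lem-U}
For $t<0$ we have $U\asymp|t|+\rho^q$ and
$$U-|t|\asymp DU\asymp\min\{\rho^q,\ |t|^{1-\gamma/q}\rho^\gamma\},\qquad \N_0(U)\asymp DU/U .$$
\end{lem}

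\begin{proof}
All but the last relation follow from $X>0$, from \eqref{lim}, and from $X\asymp\Phi-1\asymp e^{\gamma\sigma}$ near $-\infty$. Next, $\N_0(U)=j(1-V)$. Since $q>2k/\kappa$, the limit $Q(q)/j$ of $V$ is less than $1$. In view of \eqref{V1}, it suffices to show $V<1$ everywhere.

Regard $V$ as a function of $\Phi$, which solves a scalar ODE. Where $V=1$ we have $X=q(1-1/\Phi)$, and \eqref{eqV} gives $V'=\Phi X(1-\beta k+\beta\nu X)$. The last factor increases with $\Phi$. So for some $\Phi_0\in(1,\infty]$ the constant $1$ is a supersolution for $\Phi\le\Phi_0$ and a subsolution for $\Phi\ge\Phi_0$. By \eqref{V1}, $V<1$ up to $\Phi_0$. If $V$ reached $1$ later it would stay at least $1$, contrary to its limit.
\end{proof}

\subsection{Geometric properties of the solitons}\label{sec-geom}
\begin{itemize}
\item The metric $S_{e_1}\rho^{-2}dx^2$ moves by translation in $z_1$. It is smooth outside the half-plane $\{y=0,\ z_1\ge t\}$ and has $R=(N-1)j/\varrho$. The edge of the half-plane lies at finite distance.
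\item For $t<0$ the metric $U\rho^{-2}dx^2$ shrinks along the dilations of $\R^N$. It is complete because $U\ge|t|$. Its scalar curvature $R=(N-1)jV/U$ is positive and tends to zero as $\rho\to\infty$.
\item Neither metric satisfies \eqref{grad}. That equation gives $d|\nabla f|_g^2=2(R-c)\,df$, so $dR\wedge df=0$. Moreover $df$ cannot vanish on an open set where $dR\ne0$. Hence a piece of a level set of $R$ would be a regular level set of $f$, and therefore totally umbilic. Umbilicity is conformally invariant. But the level sets of $R$ are the Euclidean cylinders $S^d\times\R^{k-1}$ and $S^{d-1}\times\R^k$, which have no umbilic points.
\end{itemize}

\section{Uniqueness for the flat equation}\label{sec-uniq}

In this section $\Delta$ is the Euclidean Laplacian, and solutions are smooth and positive on $\Rs$. For $0<b<d-2$ we have $-\Delta\rho^{-b}=b(d-2-b)\rho^{-b-2}>0$. If also $0<\alpha<b$, then for $K$ large
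\begin{equation}\label{H}
H_{\alpha,b}:=r^\alpha\rho^{-b}+K\rho^{\alpha-b}\quad\text{satisfies}\quad-\Delta H_{\alpha,b}\ge c\,r^\alpha\rho^{-b-2}.
\end{equation}
Indeed, $-\Delta(r^\alpha\rho^{-b})\ge b(d-2-b)r^\alpha\rho^{-b-2}-Cr^{\alpha-2}\rho^{-b}$. The last term is absorbed by the first where $\rho/r$ is small, and by $-K\Delta\rho^{\alpha-b}$ elsewhere.

The next result says that an eternal solution is determined by the times at which its end closes.

\begin{prop}\label{prop-liou}
Let $k\ge2$ and let $\tau:\R^k\to\R$ be Lipschitz. The flat equation has at most one solution on $\Rs\times\R$ such that $|W-(\tau(z)-t)_+|\le C\rho$ for some $C$.
\end{prop}

\begin{proof}
Let $W_1,W_2$ be two such solutions. A time translation only adds a constant to $\tau$, so it suffices to show that they agree for $t\le-1$. There $W_i\le|t|+C(1+r)$. Put $b=\kappa-1$, so that $1<\kappa/2<b<d-2$. Then
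$$|u_1-u_2|\le C(|t|+r)^{\kappa/2}\rho^{-b-2},\qquad |v_1-v_2|\le C(|t|+r)^{\kappa/2-1}\rho^{-b}.$$
Let $Z(\cdot,t)$ be the Newtonian potential of $jm(u_1-u_2)(\cdot,t)$. We apply \eqref{H} and the maximum principle to truncations of $|u_1-u_2|$ with compact support in $\Rs$. This shows that $Z$ is well defined and
$$|Z|\le C(|t|+r)^{\kappa/2}\rho^{-b}.$$
Since $b(d-2-b)=j\kappa/2+k-1$, we can fix $\alpha\in(\kappa/2,b)$ with $j\alpha<b(d-2-b)$. For $A\ge1$ set
$$\Psi=(|t|^\alpha+A)\rho^{-b}+AH_{\alpha,b}+\rho^{-\kappa}.$$
Then $Z/\Psi\to0$ as $|t|+r+\rho^{-1}\to\infty$.

For fixed $t,t'$ the function $Z(t)-Z(t')+\int_{t'}^t(v_1-v_2)$ is harmonic on $\Rs$. Its ratio to the strictly superharmonic function $\Psi(\cdot,-1)$ tends to zero as $r+\rho^{-1}\to\infty$, so it vanishes. Thus $Z_t=v_2-v_1$.

Suppose $Z>0$ somewhere. Then $Z/\Psi$ attains a maximum $\eps>0$ on $\{t\le-1\}$. At that point $Z_t\ge\eps\Psi_t$ and $\Delta Z\le\eps\Delta\Psi$, that is,
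$$v_1-v_2\le\eps\alpha|t|^{\alpha-1}\rho^{-b},\qquad jm(u_1-u_2)\ge-\eps\Delta\Psi .$$
By concavity of $u\mapsto u^m$ we have $v_1-v_2\ge m\rho^2W_1^{-1}(u_1-u_2)$. Combining these inequalities,
$$j\alpha|t|^{\alpha-1}\big(|t|+C(1+r)\big)\ge b(d-2-b)|t|^\alpha+cA(1+r^\alpha).$$
By Young's inequality this is false when $A$ is large. So $Z\le0$, and by symmetry $Z=0$.
\end{proof}

\begin{prop}\label{prop-fwd}
Let $0<q<2$. Two solutions of the flat equation on $\Rs\times[0,\infty)$ which have the same initial data and satisfy $W_i\le C(1+r)^q$ coincide.
\end{prop}

\begin{proof}
Let $Z=\int_0^t(v_2-v_1)$. Then $-\Delta Z=jm(u_1-u_2)$ and $|Z|\le Ct(1+r)^{q\kappa/2}\rho^{-\kappa}$. Take $\Psi=H_{\alpha,\kappa}+\rho^{-b}$ with $q\kappa/2<\alpha<\kappa<b<d-2$. If $Z$ is positive somewhere, then $Z/\Psi$ attains a positive maximum over a bounded time interval. At that point $Z_t\ge0$ and $-\Delta Z>0$. This means $v_2\ge v_1$ and $u_1>u_2$, a contradiction. By symmetry $Z=0$.
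\end{proof}

\section{Behavior of evolving metrics at infinity}\label{sec-tail}

We work in Fermi coordinates on $\{r\le r_0\}$ with $r_0$ small. They can be chosen so that all constants are uniform in the center $z_0$. The function $\rho\Delta_h\rho$ is smooth near $\Sigma$ and equals $d-1$ on $\Sigma$. Near $\Sigma$ we have $E=\rho^2R_h/(N-1)+2(\rho\Delta_h\rho-d+1)$, so $E$ is smooth on $M$ and vanishes on $\Sigma$. Also $\hat\Delta=\rho^2\Delta_h-(N-2)D$. For $f=f(\rho)$ and any $\varphi$ this gives
\begin{equation}\label{rad}
\hat\Delta f=D^2f-(k+O(\rho))Df,\qquad\langle\nabla f,\nabla\varphi\rangle=Df\,D\varphi .
\end{equation}
For $1\le s\le2$ the quantities $|\hat\Delta r^s|$, $Dr^s$ and $|\nabla r^s|^2/r^s$ are at most $C\rho^2r^{s-2}\le C\rho^s$. If moreover $s<k$, we can therefore fix $K$ so large that $F_s:=r^s+K\rho^s$ satisfies
\begin{equation}\label{F}
\hat\Delta F_s\le-\rho^s-2\nu\frac{|\nabla r^s|^2}{r^s},\qquad |DF_s|\le C\rho^s,\qquad|\nabla F_s|\le C\rho\,r^{s-1}.
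\end{equation}

The comparison principle needs no boundary condition on $\Sigma$. The argument is the one in \cite[Section 3]{Sc}.

\begin{lem}\label{lem-comp}
Let $\Omega\subset M$ be open. Let $W_1,W_2$ be smooth and bounded on $(\bar\Omega\setminus\Sigma)\times[t_0,t_1]$, with $W_2\ge c\rho^2$ for some $c>0$. Suppose $\Pp[W_1]\le0\le\Pp[W_2]$ wherever $W_1>W_2$. If $W_1\le W_2$ at $t=t_0$ and on $\partial\Omega\setminus\Sigma$, then $W_1\le W_2$.
\end{lem}

\begin{proof}
Let $\bar u=u_1-u_2$ and $\bar v=v_1-v_2$ where $W_1>W_2$, and let both be zero elsewhere. Kato's inequality gives $jm\,\bar u_t\le L\bar v$ in distributions on $M\setminus\Sigma$. We test with a cutoff which vanishes for $\rho\le\eps$ and equals $1$ for $\rho\ge2\eps$. Since $\bar v\le C\rho^{-\kappa}$, the cutoff error is $O(\eps^{d-2-\kappa})=O(\eps^{j/2})$. Also $\bar u\le C\rho^{-\kappa-2}$ is integrable, and $\bar v\le C\bar u$ because $w_2\ge c$. Hence $\int\bar u(t)\le C\int_{t_0}^t\int\bar u$, and $\bar u=0$.
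\end{proof}

\begin{lem}\label{lem-ap}
Any smooth solution of \eqref{eqW} on $(M\setminus\Sigma)\times[0,T]$ with $W(\cdot,0)\le\max a$ satisfies $W\le\max a+Ct$, where $C$ depends only on $h$ and $\rho$. If $W(\cdot,0)=a$, then also $w\ge c>0$ and $tW_t\le W$.
\end{lem}

\begin{proof}
Let $\eta=1-\log^2(\rho/\rho_0)$ with $\rho_0$ small. On the shell $\{\eta>0\}$ the function $(\max a+Ct)\eta^{-2}$ has $\N=O(\eta^{-2})$. So it is a strict supersolution for large $C$, and it is infinite on the boundary of the shell. This bounds $W$ on $\{\rho=\rho_0\}$. On the remaining compact set we compare with $\max a+Ct$.

Near $\Sigma$ we have $L\rho^{-1}<0$, and $L(1+K\rho^2)>0$ for large $K$. For small $c$ and any $\eps>0$, the function $v-c(1+K\rho^2)+\eps/\rho$ is positive initially, on the boundary of a small tube, and close to $\Sigma$. At a first zero we would have $v_t\le0<Lv$, contradicting \eqref{fd}. Letting $\eps\to0$ bounds $w$ from below.

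Finally, Lemma \ref{lem-comp} gives $\vartheta^{-1}W(x,\vartheta t)\le W(x,t)$ for $\vartheta>1$. Differentiating at $\vartheta=1$, as in \cite{BC}, yields $tW_t\le W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-tail}]
{\em Existence and uniqueness.} Uniqueness follows from Lemmas \ref{lem-comp} and \ref{lem-ap}. The Yamabe flow on $M$ starting from $a(\rho^2+1/i)^{-1}h$ exists up to a time $T_i^*\le\infty$, and its volume tends to zero if $T_i^*$ is finite \cite{H,Y}. These solutions increase with $i$, hence so do the times $T^*_i$. They obey the upper bound of Lemma \ref{lem-ap}. By parabolic regularity \cite{LSU} they converge to a smooth solution on $(M\setminus\Sigma)\times[0,T^*)$, where $T^*=\lim T_i^*$. If $T^*<\infty$, then $|\frac d{dt}\int u_i|\le C\int v_i\le C$. It follows that $\int u(t)\le C(T^*-t)$, and the solution is maximal.

{\em Lower bound.} Let $T=a(z_0)$ and $W^-=T-t-AF_1$. Where $W^->0$, \eqref{F} gives $\N(W^-)\ge A\rho/T\ge E$ for large $A$. For large $A$ we also have $W^-\le W$ at $t=0$ and on $r=r_0$. So $W\ge a(z_0)-t-Cr$. On the fiber $z=0$ this is the lower bound in \eqref{lip}. It also shows $T^*\ge\max_\Sigma a$.

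{\em Upper bound.} Fix a bounded time interval, on which $W\le C_1$. For $T\ge a(z_0)$ and $\theta=T-t>0$ put
$$W^+=\theta+AF_1+B^2\rho^2/\theta,\qquad\chi=B^2\rho^2/\theta^2,\qquad\omega=\theta\chi/W^+ .$$
Then $W^+_t+1=\chi$ and $\omega\le\chi/(1+\chi)\le\min\{1,\chi,\sqrt\chi/2\}$. Also $|\nabla W^+|/W^+\le2\omega+C(A/B)\sqrt\chi$. Since $4\nu=j+2k-4$ and $k\ge2$, for $B\ge A$ we obtain
\begin{align*}
\N(W^+)&\le-\frac{A\rho}{W^+}+(4-2k+Cr_0)\,\omega+(j+2k-4)\,\omega^2+C\frac AB\chi\\
&\le-\frac{A\rho}{W^+}+\Big(\frac j4+Cr_0+C\frac AB\Big)\chi .
\end{align*}
Choose $A$ so large that $A\rho/C_1\ge|E|$, and that $W^+\ge W$ at $t=0$ and on $r=r_0$. Then choose $B$ large. We get $\Pp[W^+]\ge0$ wherever $W^+<W$, so $W\le W^+$. At a point $(x,t)$ with $z=0$ we take $T=\max\{a(z_0),t\}+\rho$. This completes the proof of \eqref{lip}.

For $t<T_1$ the function $W$ is now bounded above and below. As $\hat g$ is complete with bounded geometry, $g(t)$ is complete with bounded curvature.

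{\em Smooth extension.} Let $t_0>a(z_0)$. By \eqref{lip}, $w\le A/(2\rho)$ for some $A$ on a small set $\{\rho\le r_1,|z|\le r_1\}$, for $t$ in a given compact interval $[t_0,t_1]$. Let
$$w^+=A/\varrho,\qquad\varrho^2=\rho^2+\eps^2(t-t_0)^2(r_1^2-|z|^2)^2 .$$
We have $|\nabla\varrho|_h\le1$ and $\Delta_h\varrho^2=2d+o(1)$ as $r_1,\eps\to0$. Since $\kappa/2<d-2$, the function $v^+=(w^+)^{\kappa/2}$ satisfies $Lv^+\le-c\,v^+/\varrho^2$. On the other hand $jw^+v^+_t\ge-CA\eps\,v^+/\varrho^2$. So $w^+$ is a supersolution for small $\eps$, and $w\le w^+$ by Lemma \ref{lem-comp}.

Hence $w$ lies between positive constants near $z_0$, locally uniformly for $t>t_0$. As $d>2$, the set $\Sigma$ has zero capacity, and the Caccioppoli inequality shows that $u$ solves \eqref{fd} weakly across $\Sigma$. By parabolic regularity it is smooth there.
\end{proof}

\section{Singularity profile at regular points}\label{sec-reg}

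\begin{lem}\label{lem-cpt}
Let $0<T<T^*$ and $W_i=\vartheta_i^{-1}W(\lambda_ix,T+\vartheta_it)$, where $\lambda_i,\vartheta_i\to0$. Suppose the $W_i$ are uniformly bounded on compact subsets of $\Rs\times\R$. Suppose also that for each $\ell$ there is a compact set $K\subset\Rs$ with $\liminf_i\inf_{|t|\le\ell}\int_KW_i\,dx>0$. Then a subsequence converges smoothly on compact sets to a positive solution of the flat equation.
\end{lem}

\begin{proof}
The $W_i$ solve \eqref{eqW} for rescaled backgrounds $h_i$, which converge smoothly to $dx^2$. By Lemma \ref{lem-ap}, $\partial_tW_i\le C$. So $v_i=(W_i/\rho^2)^{\kappa/2}$ satisfies $\Delta_{h_i}v_i\le C\rho^{-2}v_i$ at each time. Since $\Rs$ is connected, the weak Harnack inequality \cite[Theorem 8.18]{GT} bounds $v_i$ from below on compact sets. Equation \eqref{fd} is then locally uniformly parabolic, and the interior estimates of \cite{LSU} apply.
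\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-reg}]
Since $\xi\ne0$, we have $T<\max_\Sigma a\le T^*$. By \eqref{lip}, the functions $W_\lambda=\lambda^{-1}W(\lambda x,T+\lambda t)$ satisfy
$$|W_\lambda-(\xi\cdot z-t)_+|\le C\rho+C\lambda r^2 .$$
Lemma \ref{lem-cpt} applies, with $K$ a ball on which $\xi\cdot z$ is large and $\rho\le1$. Every subsequential limit satisfies the hypothesis of Proposition \ref{prop-liou} with $\tau=\xi\cdot z$. So does $S_\xi$, because $0\le S_\xi-(\xi\cdot z-t)_+\le|\xi|\rho/2$. Hence every limit equals $S_\xi$.
\end{proof}

\section{Singularity profile at critical points}\label{sec-crit}

In this section $k\ge3$, and we fix $s\in(q,2)$ and $T_0\in(T_1,T^*)$. We consider any center $z_0\in\Sigma$ and any $T\in[T_1,T_0]$, and put $\theta=T-t$. Constants are uniform in $z_0$ and $T$.

\subsection{Barriers}
We first remove the terms that are linear in $y$. With $e=\partial_yE(z_0)$ let
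$$P=\Big[\Big(\frac{\partial_ya(z_0)}T+\frac e{2k}\Big)\Big(\frac\theta T\Big)^{2k/j}-\frac e{2k}\Big]\cdot y,\qquad\widetilde W=e^{-P}W .$$
At $t=0$ we have
\begin{equation}\label{init}
e^P(\widetilde W-T)=a(0,z)-T+O(r^2).
\end{equation}
Moreover $j\theta P_t=-2kP-e\cdot y$, $\hat\Delta P=-(j+2k)P+O(\rho^2)$ and $E=e\cdot y+O(r^2)$. So for any positive function $Y$ the linear terms cancel in \eqref{eqW}, and
\begin{equation}\label{eqY}
\Pp[e^PY]=je^P\big(Y_t+1+P_t\,(Y-\theta)\big)-\M(Y)+O(r^2).
\end{equation}
Here $\M(Y)=\N(Y)+\kappa\langle\nabla P,\nabla Y\rangle/Y$, and the error does not depend on $Y$.

For $\lambda>0$ and $0<\vartheta\le T$ we define
$$W_{\lambda,\vartheta}(x,t)=\vartheta^{-1}\widetilde W(\lambda x,T+\vartheta t)\quad\text{on}\quad\mathcal Q_\ell=\{r\le\ell,\ \rho>0,\ -1\le t<0\}.$$
The parabolic boundary of $\mathcal Q_\ell$ is the part where $t=-1$ or $r=\ell$. Let $\delta=\min\{s/q-1,\,1/q,\,2k/j\}$ and $\zeta(t)=1-|t|^\delta$.

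\begin{lem}\label{lem-bar}
There are $C_0\ge1$ and $0<\eps_0\le1/(3C_0)$ with the following property. Let $\ell\ge1$, $0<\eps\ell\le\eps_0$, $\lambda\ell\le\eps_0\eps$ and $b\in[\frac12,1]$. Set
$$Y^\pm=U(be^{\pm C_0\eps\zeta}\rho,t)\pm\eps(1+\zeta)F_s,\qquad Y^0=|t|-\eps(1+\zeta)F_2 .$$
Then each of the inequalities $W_{\lambda,\vartheta}\le Y^+$, $W_{\lambda,\vartheta}\ge Y^-$ and $W_{\lambda,\vartheta}\ge Y^0$ holds in $\mathcal Q_\ell$ if it holds on the parabolic boundary.
\end{lem}

\begin{proof}
We work in the rescaled variables. There \eqref{F} is unchanged, the error in \eqref{rad} is $O(\lambda\rho)$, and \eqref{eqY} holds with $\theta=|t|$ and error $O(\lambda^2r^2)$. Also
$$|P|+|\nabla P|\le C\lambda\rho,\qquad|P_t|\le C\lambda\rho\,|t|^{\delta-1}.$$
Write $Y=Y^\pm=Z+G$ with $G=\pm\eps(1+\zeta)F_s$, and let $X=DZ/Z$. Since $C_0\eps\le1/3$, Lemma \ref{lem-U} applies to $Z$ with constants independent of $C_0$. In particular $\rho^s/Z\le C\ell$. We have
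$$Y\M(Y)=D^2Z-kDZ+O(\lambda\rho)DZ+\hat\Delta G+\nu\frac{|\nabla Y|^2}Y+O(\lambda\ell)\,\eps\rho^s .$$
Put $\mathcal E=CX(\eps\rho^s/Z+\lambda\rho)$ with $C$ large.

For $Y^+$ we use $Y\ge Z$ and $Y\ge G$ to get
$$\frac{|\nabla Y|^2}Y\le\frac{(DZ)^2}Z+C\eps X\rho^s+2\eps(1+\zeta)\frac{|\nabla r^s|^2}{r^s}+C\eps^2\frac{\rho^{2s}}Z .$$
By \eqref{F}, if $\eps_0$ is small then $\hat\Delta G$ absorbs $\nu$ times the last two terms, as well as $O(\lambda\ell)\eps\rho^s$. So $Y\M(Y)\le Z(\N_0(Z)+\mathcal E)$. As $\N_0(Z)\ge0$, this gives $\M(Y)\le\N_0(Z)+\mathcal E$.

For $Y^-$ we only need points where $Y>0$. There $Y\le Z$, so
$$\frac{|\nabla Y|^2}Y\ge\frac{|\nabla Y|^2}Z\ge\frac{(DZ)^2}Z-C\eps X\rho^s .$$
Together with $\hat\Delta G\ge\eps\rho^s$ this yields $Y\M(Y)\ge Z(\N_0(Z)-\mathcal E)$. The right side is nonnegative for small $\eps_0$, because $\N_0(Z)\ge cX$. Hence $\M(Y)\ge\N_0(Z)-\mathcal E$.

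In both cases
$$j(Y_t+1)=\N_0(Z)\pm j\eps\delta|t|^{\delta-1}(C_0DZ+F_s).$$
From $Z\asymp|t|+\rho^q$ we get $\rho^s/Z^2+\rho/Z\le C|t|^{\delta-1}$. Therefore
$$\mathcal E+|e^P-1|\,\N_0(Z)\le C(\eps+\lambda)|t|^{\delta-1}DZ .$$
Also $\big|Y-|t|\big|\le C(DZ+F_s)$ and $r^2\le\ell F_s$. Inserting these bounds in \eqref{eqY} gives
$$\pm\Pp[e^PY^\pm]\ge|t|^{\delta-1}\big[(cC_0\eps-C\eps-C\lambda\ell)\,DZ+(c\eps-C\lambda\ell)\,F_s\big].$$
This is nonnegative if we choose first $C_0$ large and then $\eps_0$ small. The computation for $Y^-$ also applies to $Y^0$, with $Z=|t|$, $X=0$ and exponent $2<k$. Lemma \ref{lem-comp} finishes the proof.
\end{proof}

\subsection{Trapping between two shrinkers}
To place a shrinker below the solution we need to know that $w$ becomes large in a full neighborhood of $z_0$.

\begin{lem}\label{lem-ign}
Suppose $\widetilde W\ge\theta-Ar^2$ for $r\le r_1$ and $0\le t<T$. For each $\Lambda>0$ there is $r_2>0$, uniform in $z_0$ and $T$, such that $v\ge\Lambda$ for $r\le r_2$ and $0\le t<T$.
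\end{lem}

\begin{proof}
By Lemma \ref{lem-ap}, $jw\ge c_1>0$ for $t\le T_0$. Let $\sigma=B\theta/r^2$ and $0<\alpha\le1$. We have $\frac12\le|\nabla r|_h^2\le2$ and $|\Delta_hr|\le C/r$. So there is $C_1\ge1$, independent of $B$ and $\alpha$, such that $\Delta_hr^\alpha\le C_1\alpha r^{\alpha-2}$ and
$$\Delta_h(r^\alpha e^\sigma)\ge(2\sigma^2-C\sigma-C)\,r^{\alpha-2}e^\sigma\ge-C_1r^{\alpha-2}e^\sigma .$$
Fix $B=(C_1+2)/c_1$. The hypothesis gives $w\ge\frac12(\theta/r^2-A)$. Hence there is $\eta\in(0,\frac12)$ such that $v\ge2\Lambda$ wherever $\eta e^\sigma\ge\frac12$. With $\alpha=\eta/C_1$, the function $f=r^\alpha(1-\eta e^\sigma)$ satisfies
$$jwf_t-\Delta_hf\ge\eta\,r^{\alpha-2}.$$

For small $r_3$ consider the region $\{r<r_3,\ \eta e^\sigma<\frac12,\ t<T\}$. It lies in $\{t>0\}$, and $f\ge r^\alpha/2$ in it. For $\eps>0$ the function
$$\Xi=v-2\Lambda+4\Lambda r_3^{-\alpha}f+\eps/\rho$$
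is positive on the lateral boundary of this region and close to $\Sigma$. If $\Xi$ had a negative minimum up to some time $t_1<T$, then $v<2\Lambda$ at that point. Since $\Delta_h\rho^{-1}<0$, we would get
$$0\ge jw\,\Xi_t-\Delta_h\Xi\ge-C\Lambda+4\Lambda\eta\,r_3^{-2},$$
which is false for small $r_3$. Letting $\eps\to0$, we obtain $v\ge2\Lambda-4\Lambda(r/r_3)^\alpha$ for $r\le r_3$ and $0\le t<T$.
\end{proof}

\begin{prop}\label{prop-trap}
For each $K_0$ there are positive constants $r_1,\theta_1,A,b_-,b_+$ such that the following hold for $r\le r_1$ and $0<\theta\le\theta_1$.
\begin{itemize}
\item[(i)] If $a(0,z)\le T+K_0|z|^2$ for $|z|\le r_0$, then $\widetilde W\le U(b_+\rho,-\theta)+Ar^s$.
\item[(ii)] If $a(0,z)\ge T-K_0|z|^2$ for $|z|\le r_0$, then $\widetilde W\ge U(b_-\rho,-\theta)-Ar^s$.
\end{itemize}
\end{prop}

\begin{proof}
We use Lemma \ref{lem-bar} with $\ell=b=1$ and $\eps=\eps_0$. To return to the original variables we use the identity
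\begin{equation}\label{scal}
\vartheta\,U(\rho/\lambda,t/\vartheta)=U(\vartheta^{1/q}\rho/\lambda,t).
\end{equation}

(i) By \eqref{init}, $W_{\lambda,T}\le1+C\lambda^2r^2$ at $t=-1$. By \eqref{lip}, $W_{\lambda,T}\le|t|+C\lambda$ on $r=1$. So for a small fixed $\lambda$ we have $W_{\lambda,T}\le Y^+$ on the parabolic boundary, and hence in $\mathcal Q_1$.

(ii) In the same way $W_{\lambda,T}\ge Y^0$ for a small fixed $\lambda$. Thus $\widetilde W\ge\theta-A_1r^2$ near $z_0$ for $0\le t<T$, and Lemma \ref{lem-ign} applies. Now take $\vartheta=2A_1\lambda^2/\eps$ and let $\lambda$ decrease. In $\mathcal Q_1$ we obtain
\begin{equation}\label{two}
W_{\lambda,\vartheta}\ge\max\big\{|t|-\tfrac\eps2F_s,\ \Lambda(\lambda)\rho^2\big\},\qquad\Lambda(\lambda)\to\infty\ \text{ as }\lambda\to0 .
\end{equation}
Since $\gamma>s$, Lemma \ref{lem-U} provides $\rho_1>0$ such that $U-|t|\le\frac\eps2F_s$ on the part of the parabolic boundary where $\rho\le\rho_1$. There the first bound in \eqref{two} gives $W_{\lambda,\vartheta}\ge Y^-$. Where $\rho\ge\rho_1$ the second bound gives the same, once $\lambda$ is small. So $W_{\lambda,\vartheta}\ge Y^-$ in $\mathcal Q_1$.
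\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{thm-crit}]
Let $z_0$ be a critical point, $T=a(z_0)$ and $T<T_0<T^*$. Both parts of Proposition \ref{prop-trap} apply. Call $b>0$ {\em admissible} if, for some $A$,
$$\widetilde W\le U(b\rho,-\theta)+Ar^s\quad\text{for all sufficiently small $r$ and $\theta>0$.}$$
Let $b_*$ be the infimum of the admissible numbers. Since $s>q$, we have $b_-\le b_*\le b_+$. Put $W_\lambda=W_{\lambda,\vartheta}$ with $\vartheta=(b_*\lambda)^q$. By \eqref{scal}, for any $\ell$ and $\eps>0$,
\begin{equation}\label{almost}
W_\lambda\le U(e^{\eps/2}\rho,t)+\tfrac\eps2F_s\quad\text{in $\mathcal Q_\ell$, for all small $\lambda$.}
\end{equation}

{\em Convergence for $t<0$.} By Proposition \ref{prop-trap} and interior estimates, any sequence $\lambda_i\to0$ has a subsequence along which $W_{\lambda_i}$ converges smoothly on compact subsets of $\Rs\times(-\infty,0)$. The limit $W_\infty$ is a positive solution of the flat equation, because $P\to0$ under the rescaling. By the definition of $b_*$ we have $W_\infty\le U$.

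Suppose $W_\infty\not\equiv U$. By the strong maximum principle, $W_\infty<U$ on all of $\Rs$ at some negative time. After multiplying the $\lambda_i$ by a constant, we may assume that this time is $-1$. By Lemma \ref{lem-U}, for $\eps\le\eps_0$,
$$U(e^{\eps/2}\rho,t)-U(e^{-2C_0\eps}\rho,t)\le C\eps\min\{\rho^q,|t|^{1-\gamma/q}\rho^\gamma\}.$$
Since $q<s<\gamma$, there are $\ell\ge1$ and $\rho_1>0$, {\em independent of $\eps$}, such that the right side is at most $\frac\eps2F_s$ on $\{r=\ell\}$ and on $\{t=-1,\rho\le\rho_1\}$. On the compact set $\{t=-1,\ \rho\ge\rho_1,\ r\le\ell\}$ we have $W_\infty<U(e^{-2C_0\eps}\rho,-1)$ if $\eps$ is small. Fix such an $\eps\le\eps_0/\ell$. Using \eqref{almost}, for large $i$ we get
$$W_{\lambda_i}\le U(e^{-2C_0\eps}\rho,t)+\eps F_s$$
on the parabolic boundary of $\mathcal Q_\ell$. Lemma \ref{lem-bar} with $b=e^{-2C_0\eps}$ now gives
$$W_{\lambda_i}\le U(e^{-C_0\eps}\rho,t)+2\eps F_s\quad\text{in }\mathcal Q_\ell .$$
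So $e^{-C_0\eps}b_*$ is admissible, a contradiction. Hence $W_\lambda\to U$ for $t<0$.

{\em Convergence for all $t$.} Let $\bar W_\lambda=\vartheta^{-1}W(\lambda x,T+\vartheta t)$, again with $\vartheta=(b_*\lambda)^q$. Proposition \ref{prop-trap}(i) applies with any $T'\in[T,T_0]$ in place of $T$. Letting $\theta\to0$ gives $W(\cdot,T')\le Cr^q$ near $z_0$. So $\bar W_\lambda\le Cr^q$ for $t\ge0$. For $t\le0$, Proposition \ref{prop-trap} bounds $\bar W_\lambda$ above and below on compact sets.

We check the lower bound required in Lemma \ref{lem-cpt} for $t\ge0$. Let $\varphi$ be a standard cutoff on a ball of radius $\ell/2$ centered at a point with $\rho=\ell$ and $z=0$. Let $\bar u_\lambda$ correspond to $\bar W_\lambda$, and integrate with respect to the rescaled background. For small $\lambda$, equation \eqref{fd} gives
$$\int\bar u_\lambda(\cdot,0)\,\varphi\ge c\,\ell^{\,n+q},\qquad\Big|\frac d{dt}\int\bar u_\lambda\,\varphi\Big|\le C\ell^{\,n},\qquad n=N-2+\tfrac\kappa2(q-2).$$
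So the integral stays bounded below for $0\le t\le c'\ell^q$, and $\ell$ is arbitrary.

By Lemma \ref{lem-cpt}, subsequences of $\bar W_\lambda$ converge on $\Rs\times\R$. Each limit equals $U$ for $t<0$, hence equals $\rho^q$ at $t=0$, and is at most $Cr^q$ afterwards. By Proposition \ref{prop-fwd} there is only one such continuation of $U$. This proves the convergence, with $b=b_*$.

By the same uniqueness, the continuation is independent of $z$, radial in $y$, and satisfies $U(\lambda\rho,\lambda^qt)=\lambda^qU(\rho,t)$. So it is an expander, and $U\le C\rho^q\le C\rho$ for $\rho\le1$ and $t\ge0$. The lower bound of Lemma \ref{lem-ap} and the last step in the proof of Theorem \ref{thm-tail}, applied on $\R^d\times(\R^k/\mathbb Z^k)$, show that its metric is smooth across $\rho=0$ for $t>0$.

{\em The Type I bound.} Let $f=a|_\Sigma-T_1\ge0$. Then $|\nabla f|_h^2\le Cf$. So there is $K_0$ such that, for every center $z_0\in\Sigma$,
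\begin{equation}\label{osc}
|a(0,z)-a(z_0)|\le\tfrac12f(z_0)+K_0|z|^2 .
\end{equation}
Let $t<T_1$. If $a(z_0)-t$ is smaller than a suitable constant, we apply Proposition \ref{prop-trap} with $T=a(z_0)\pm\frac12f(z_0)$. Otherwise we use \eqref{lip}. In both cases
$$W\asymp a(z_0)-t+\rho^q$$
on the fiber over $z_0$, for small $\rho$.

Let $x_0$ be near $\Sigma$, let $T_1/2\le t_0<T_1$, and put $\omega=W(x_0,t_0)$. By the last estimate and \eqref{osc}, we have $W\asymp\omega$ on the unit $\hat g$-ball about $x_0$ during the time interval $[t_0-c\omega,t_0]$. The function $\omega^{-1}W(x,t_0+\omega t)$ solves \eqref{eqW} on a background of bounded geometry. Interior estimates give
$$|\mathrm{Rm}|(x_0,t_0)\le C/\omega\le C/(T_1-t_0).$$
Away from $\Sigma$ the curvature stays bounded, because $T_1<T^*$.
\end{proof}

\begin{thebibliography}{FKTY}

\bibitem[BC]{BC} Ph. B\'enilan and M. G. Crandall, {\em Regularizing effects of homogeneous evolution equations}, in Contributions to Analysis and Geometry, Johns Hopkins Univ. Press, 1981, 23--39.

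\bibitem[B1]{B1} S. Brendle, {\em Convergence of the Yamabe flow for arbitrary initial energy}, J. Differential Geom. 69 (2005), 217--278.

\bibitem[B2]{B2} S. Brendle, {\em Convergence of the Yamabe flow in dimension 6 and higher}, Invent. Math. 170 (2007), 541--576.

\bibitem[CSZ]{CSZ} H.-D. Cao, X. Sun and Y. Zhang, {\em On the structure of gradient Yamabe solitons}, Math. Res. Lett. 19 (2012), 767--774.

\bibitem[CD]{CD} B. Choi and P. Daskalopoulos, {\em Yamabe flow: steady solitons and Type II singularities}, Nonlinear Anal. 173 (2018), 1--18.

\bibitem[CDK]{CDK} B. Choi, P. Daskalopoulos and J. King, {\em Type II singularities on complete non-compact Yamabe flow}, J. Reine Angew. Math. 772 (2021), 83--119.

\bibitem[Ch]{Ch} B. Chow, {\em The Yamabe flow on locally conformally flat manifolds with positive Ricci curvature}, Comm. Pure Appl. Math. 45 (1992), 1003--1014.

\bibitem[DKS]{DKS} P. Daskalopoulos, J. King and N. Sesum, {\em Extinction profile of complete non-compact solutions to the Yamabe flow}, Comm. Anal. Geom. 27 (2019), 1757--1798.

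\bibitem[DS]{DS} P. Daskalopoulos and N. Sesum, {\em The classification of locally conformally flat Yamabe solitons}, Adv. Math. 240 (2013), 346--369.

\bibitem[FM]{FM} P. C. Fife and J. B. McLeod, {\em The approach of solutions of nonlinear diffusion equations to travelling front solutions}, Arch. Ration. Mech. Anal. 65 (1977), 335--361.

\bibitem[FKTY]{FKTY} M. Fila, J. R. King, J. Takahashi and E. Yanagida, {\em Solutions with snaking singularities for the fast diffusion equation}, Trans. Amer. Math. Soc. 374 (2021), 8775--8792.

\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger, {\em Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem[H]{H} R. S. Hamilton, {\em Lectures on geometric flows}, unpublished, 1989.

\bibitem[HP]{HP} M. A. Herrero and M. Pierre, {\em The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$}, Trans. Amer. Math. Soc. 291 (1985), 145--158.

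\bibitem[K]{K} J. R. King, {\em Self-similar behaviour for the equation of fast nonlinear diffusion}, Philos. Trans. Roy. Soc. London Ser. A 343 (1993), 337--375.

\bibitem[LSU]{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, {\em Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem[MP]{MP} R. Mazzeo and F. Pacard, {\em A construction of singular solutions for a semilinear elliptic equation using asymptotic analysis}, J. Differential Geom. 44 (1996), 331--370.

\bibitem[P]{P} M. Pierre, {\em Uniqueness of the solutions of $u_t-\Delta\varphi(u)=0$ with initial datum a measure}, Nonlinear Anal. 6 (1982), 175--187.

\bibitem[R]{R} F. Rothe, {\em Convergence to pushed fronts}, Rocky Mountain J. Math. 11 (1981), 617--634.

\bibitem[SY]{SY} R. Schoen and S.-T. Yau, {\em Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. 92 (1988), 47--71.

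\bibitem[Sc]{Sc} M. B. Schulz, {\em Incomplete Yamabe flows and removable singularities}, J. Funct. Anal. 278 (2020); arXiv:1907.02059.

\bibitem[SS]{SS} H. Schwetlick and M. Struwe, {\em Convergence of the Yamabe flow for ``large'' energies}, J. Reine Angew. Math. 562 (2003), 59--100.

\bibitem[V]{V} J. L. V\'azquez, {\em Smoothing and Decay Estimates for Nonlinear Diffusion Equations}, Oxford Univ. Press, 2006.

\bibitem[Y]{Y} R. Ye, {\em Global existence and convergence of Yamabe flow}, J. Differential Geom. 39 (1994), 35--50.

\end{thebibliography}

\end{document}
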